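# Embedded parabolic minimal surfaces and the Fontenele–Xavier conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every injective conformal minimal immersion $\mathbb C\to\mathbb R^3$ parametrizes a plane or a helicoid, as conjectured by Fontenele and Xavier in 2009. No completeness, properness or curvature bound is assumed. The result follows from a theorem valid for every topological type: an injectively immersed parabolic minimal surface in $\mathbb R^3$ has finite area in every ball. We deduce that complete embedded recurrent minimal surfaces are proper, and that polar sets are removable for injective conformal minimal immersions. We also prove that two disjoint parabolic minimal surfaces lie in parallel planes.

## 1. Introduction

An injective entire function is affine. This follows from Bieberbach's estimate by scaling. Fontenele and Xavier [FX] proved a Riemannian version of that estimate, motivated by a conjectured analogue of this rigidity for minimal surfaces. We prove their conjecture.

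**Theorem A.** *Let $X:\mathbb C\to\mathbb R^3$ be an injective conformal minimal immersion. Then $X$ is a proper embedding, and $X(\mathbb C)$ is a plane or a helicoid.*

The conclusion was known when $X$ is proper, by Meeks and Rosenberg [MR1], and when $X$ is complete, by Colding and Minicozzi [CM2]. The difficulty is that the conformal type gives no evident control on the induced metric.

We obtain such control for all *parabolic* surfaces. Without boundary, these are the surfaces on which Brownian motion is recurrent. The definition in Section 2 also allows a compact boundary.

**Theorem B.** *Let $M$ be a connected parabolic surface of any topological type, with compact and possibly empty boundary. Let $X:M\to\mathbb R^3$ be an injective conformal minimal immersion. Then $X^{-1}(B)$ has finite area for every ball $B\subset\mathbb R^3$. If the induced metric is complete, then $X$ is proper.*

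Complete embedded minimal surfaces were known to be proper if they have finite topology [CM2], positive injectivity radius [MR2], or finite genus and countably many ends [MPR3]. Theorem B restricts neither the genus, nor the ends, nor the local geometry.

The next result is the analogue of the fact that univalent functions have no essential singularities.

**Theorem C.** *Let $U$ be a Riemann surface, $E\subset U$ a closed polar set, and $X:U\setminus E\to\mathbb R^3$ an injective conformal minimal immersion. Then $X$ extends continuously to $\widehat X:U\to\mathbb R^3\cup\{\infty\}$. On the open set $U_0=\widehat X^{-1}(\mathbb R^3)$, the extension is an injective conformal minimal immersion.*

Thus an isolated singularity is either removable or a proper annular end. Such ends are classified asymptotically in [MP].

**Corollary D.** *Every injective conformal minimal immersion into $\mathbb R^3$ of a parabolic Riemann surface of finite genus, without boundary, is obtained by deleting a closed polar set from a properly embedded minimal surface of the same genus. In genus zero, that surface is a plane, a helicoid, a catenoid or a Riemann minimal example.*

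Conversely, properly embedded minimal surfaces of finite genus are recurrent [MPR1], so this description is exact. In particular, a complete embedded minimal surface of finite genus is proper if and only if it is recurrent. We do not decide whether all such surfaces are recurrent, which is now equivalent to the embedded Calabi–Yau conjecture for finite genus [MPR3] in the case of empty boundary.

The method also gives a strong half-space theorem.

**Theorem E.** *Let $X:M\to\mathbb R^3$ and $Y:S\to\mathbb R^3$ be nonconstant conformal harmonic maps, possibly branched, of connected parabolic surfaces without boundary. If their images are disjoint, then they lie in distinct parallel planes.*

Hoffman and Meeks [HM] proved this conclusion for two proper surfaces. Bessa, Jorge and Pessoa [BJP] proved it when one surface is recurrent and the other is complete with bounded curvature. See [F, N] for related results. In Theorem E neither surface need be complete, proper or of bounded curvature.

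No hypothesis in the area statement of Theorem B can be dropped:

- Without injectivity, $z\mapsto(e^z,0)$ is a counterexample.
- In $\mathbb R^4$, the injective curve $z\mapsto(e^z,e^{\sqrt2z})$ is a counterexample.
- Without parabolicity, the infinitely spiralling discs of [CM1] are counterexamples.

### Method and credit

Let $Z_\infty$ be the set of points of $\mathbb R^3$ near which the surface has infinite area. The proof of Theorem B has three steps.

1. The set $Z_\infty$ satisfies the maximum principle of a minimal surface. This adapts White's theorem on area blow-up sets [W] to parabolic cutoff functions.
2. The function $\operatorname{dist}(\cdot,Z_\infty)^{1/2}$ is superharmonic on any minimal surface disjoint from $Z_\infty$. For the distance to a proper minimal hypersurface, this inequality is due to Colding and Minicozzi [CM3]. We prove it for closed sets with no regularity.
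3. An injectively immersed parabolic surface does not meet its own set $Z_\infty$. This is the main new step. It replaces the familiar principle that limit leaves of minimal laminations are stable, which is unavailable without curvature bounds. Its proof combines a concave function of the normal distance, as in [BJP, F], with the classical device of dividing by a first eigenfunction.

Parabolicity then forces $Z_\infty=\emptyset$. The proofs of Theorems B, C and E use only classical analysis. Theorem A and the genus zero case of Corollary D also use the classification of properly embedded surfaces in [MR1, MPR2].

## 2. Preliminaries

Unless stated otherwise, surfaces are smooth, connected and not necessarily orientable, with compact and possibly empty boundary. Immersions are smooth up to the boundary.

For a minimal immersion $X:M\to\mathbb R^3$, the symbols $\nabla$, $\Delta$ and all integrals refer to the induced metric. We write $A$ for the second fundamental form and $T=T_z$ for the tangent plane, viewed as a linear subspace of $\mathbb R^3$. Euclidean derivatives are denoted by $D$, and $\operatorname{tr}_P$ is the trace of a quadratic form over a two-plane $P$. Minimality gives
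$$\Delta(f\circ X)=\operatorname{tr}_T D^2f. \tag{2.1}$$
We often write $f$ for $f\circ X$.

A surface $M$ is **parabolic** if there are compactly supported Lipschitz functions $\eta_k:M\to[0,1]$ such that each compact set lies in $\{\eta_k=1\}$ for all large $k$, and
$$\int_M|\nabla\eta_k|^2\longrightarrow0.$$
This condition is conformally invariant. The symbol $\eta_k$ always denotes such a sequence.

We use the following classical facts [AS, G, R].

- If $\partial M=\emptyset$, parabolicity is equivalent to recurrence, and to the constancy of all positive superharmonic functions.
- A closed polar set has zero length, disconnects no domain, and is removable for bounded harmonic functions.
- Deleting a compact polar set from the interior of a compact Riemann surface, with or without boundary, leaves a parabolic surface.
- A domain with nonpolar complement in a closed Riemann surface has a Green function, so it is not parabolic.

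If $h\in C^2(M)$ and $\xi$ is Lipschitz with compact support, integration by parts and Cauchy's inequality give
$$\int_M\xi^2h\Delta h\le\int_Mh^2|\nabla\xi|^2+\int_{\partial M}\xi^2|h|\,|\nabla h|. \tag{2.2}$$

The usual lower area bound holds on parabolic surfaces without completeness.

**Lemma 2.1.** *Let $X:M\to\mathbb R^3$ be a minimal immersion of a parabolic surface, and let $z\in M$. Let $r$ be either $|X-X(z)|$ or the intrinsic distance from $z$. If $R>0$ and $r\ge R$ on $\partial M$, then $\operatorname{Area}\{r<R\}\ge\pi R^2$.*

*Proof.* Put $a(s)=\operatorname{Area}\{r<s\}$. We may assume $a(R)<\infty$. The function $F=|X-X(z)|^2$ satisfies $\Delta F=4$ and $|\nabla F|\le2r$. Also $|\nabla r|\le1$.

For $0<s<s+\varepsilon<R$, let $\gamma$ equal $1$ on $[0,s]$, vanish on $[s+\varepsilon,\infty)$, and be linear in between. Testing $\Delta F=4$ against $\eta_k\gamma(r)$ gives
$$4\int\eta_k\gamma(r)\le2(s+\varepsilon)\frac{a(s+\varepsilon)-a(s)}{\varepsilon}+2R\,a(R)^{1/2}\|\nabla\eta_k\|_{L^2}.$$
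Let $k\to\infty$ and then $\varepsilon\to0$. We obtain $2a(s)\le sa'(s)$ for almost every $s$. Since $a$ is nondecreasing, it follows that $a(s)/s^2$ is nondecreasing. Its limit as $s\to0$ is at least $\pi$. ∎

## 3. Minimal sets

Call a closed set $Z\subset\mathbb R^3$ a **minimal set** if it has the following property. Whenever $f$ is smooth near $p\in Z$ and $f|_Z$ has a local maximum at $p$, there is a two-plane $P$ with $\operatorname{tr}_PD^2f(p)\le0$. These are the $(2,0)$-sets of White [W].

For a minimal immersion $X:M\to\mathbb R^3$, define
$$Z_\infty=\{p\in\mathbb R^3:\ \operatorname{Area}X^{-1}(V)=\infty\text{ for every neighbourhood }V\text{ of }p\}.$$
This set is closed. Any compact set disjoint from it has a preimage of finite area.

**Lemma 3.1.** *Let $X:M\to\mathbb R^3$ be a minimal immersion of a parabolic surface.*

*(a) $Z_\infty$ is a minimal set.*

*(b) If $\partial M=\emptyset$, then $\overline{X(M)}$ is a minimal set.*

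*Proof.* Let $Z$ be either set, and suppose the property fails at $p\in Z$ for a function $f$. Subtract $f(p)+|x-p|^4$ from $f$. Then there are $r,c>0$ such that on $\overline B_{2r}(p)$,
$$\operatorname{tr}_PD^2f\ge c\quad\text{for all }P,\qquad f\le-|x-p|^4\quad\text{on }Z.$$
Put $g=f+r^4/2$. Then $g(p)>0$, and the compact set
$$K=\{x:\ r\le|x-p|\le2r,\ g(x)\ge0\}$$
is disjoint from $Z$.

Choose $\zeta\in C_c^\infty(B_{2r}(p))$ equal to $1$ on $B_r(p)$, and let $h=(\zeta g_+^3)\circ X$. This function is $C^2$, and $h$, $|\nabla h|$ and $\Delta h$ are bounded. By (2.1), $h\Delta h\ge3c\,g_+^5$ on $X^{-1}(B_r(p))$. Moreover $h=0$ outside $X^{-1}(B_r(p)\cup K)$. Applying (2.2) with $\xi=\eta_k$ and letting $k\to\infty$, we get
$$3c\int_{X^{-1}(B_r(p))}g_+^5\le C\operatorname{Area}X^{-1}(K)+C\operatorname{Length}(\partial M).$$
In case (a), the left side is infinite and the right side is finite. In case (b), the left side is positive and the right side is zero. Both are contradictions. ∎

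**Lemma 3.2.** *Let $Z$ be a nonempty minimal set and $\delta=\operatorname{dist}(\cdot,Z)$. Let $Y:S\to\mathbb R^3\setminus Z$ be a minimal immersion of a surface without boundary. Then $\sqrt{\delta\circ Y}$ is superharmonic.*

*Proof.* A continuous function is superharmonic if every smooth function touching it from below has nonpositive Laplacian at the point of contact. So let $\varphi$ be smooth, with $\varphi\le\delta\circ Y$ near $z\in S$ and $\varphi(z)=\delta(Y(z))=d>0$. We must show that $\Delta\sqrt\varphi(z)\le0$, that is,
$$\Delta\varphi(z)\le\frac{|\nabla\varphi(z)|^2}{2d}. \tag{3.1}$$

Parametrize the surface near $z$ as a graph over $T=T_z$:
$$y\longmapsto Y(z)+y+\sigma(y),\qquad y\in T,\quad\sigma(y)\in T^\perp,\quad\sigma(y)=O(|y|^2).$$
At $y=0$, the surface Laplacian is the Euclidean Laplacian in $y$. Minimality gives $\Delta\sigma(0)=0$.

Let $p\in Z$ be a nearest point to $Y(z)$, and put $n=(Y(z)-p)/d$. For small $y$, and every $x$ with $p+x\in Z$,
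$$\varphi(y)\le|d\,n+y+\sigma(y)-x|. \tag{3.2}$$
Taking $x=0$ shows that $\nabla\varphi(z)$ is the projection of $n$ to $T$.

Let $L:\mathbb R^3\to T$ be a linear map, to be chosen below, and define
$$f(p+x)=\varphi(Lx)-|d\,n+Lx+\sigma(Lx)-x|.$$
Then $f(p)=0$, and $f\le0$ on $Z$ near $p$ by (3.2). Let $\Pi$ be the orthogonal projection to $n^\perp$. Since
$$|d\,n+b|=d+\langle n,b\rangle+\frac{|\Pi b|^2}{2d}+O(|b|^3),$$
we have
$$f(p+x)=\langle n,x\rangle+\tfrac12H(Lx,Lx)-\frac{|\Pi(Lx-x)|^2}{2d}+O(|x|^3). \tag{3.3}$$
Here $H=D^2(\varphi-\langle n,\sigma\rangle)(0)$ is a quadratic form on $T$ with trace $\Delta\varphi(z)$.

For each $\Lambda>0$, the restriction of $f+\Lambda f^2$ to $Z$ also has a local maximum at $p$. Hence there is a plane $P_\Lambda$ with
$$\operatorname{tr}_{P_\Lambda}D^2f(p)+2\Lambda\,|\operatorname{proj}_{P_\Lambda}n|^2\le0.$$
As $\Lambda\to\infty$, these planes tend to $n^\perp$. Therefore
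$$\operatorname{tr}_{n^\perp}D^2f(p)\le0. \tag{3.4}$$

Choose orthonormal bases $e_1,e_2$ of $n^\perp$ and $t_1,t_2$ of $T$ such that
$$t_1=e_1,\qquad t_2=\cos\theta\,e_2+\sin\theta\,n,\qquad\cos\theta\ge0.$$
Then $|\nabla\varphi(z)|^2=\sin^2\theta$. Put $\tau=(1+\cos\theta)/2$, and define $L$ by $Le_i=t_i/\tau$ and $Ln=0$. Now (3.3) and (3.4) give
$$\Delta\varphi(z)\le\frac{(1-\tau)^2+(\cos\theta-\tau)^2}{d}=\frac{(1-\cos\theta)^2}{2d}\le\frac{\sin^2\theta}{2d}.$$
This is (3.1). ∎

## 4. Ruling out accumulation on the surface

Let $X:M\to\mathbb R^3$ be a minimal immersion. Call a connected, smoothly bounded open set $\Omega\Subset\operatorname{int}M$ **strongly unstable** if the first Dirichlet eigenvalue of $-\Delta-\frac12|A|^2$ on $\Omega$ is negative.

The next lemma says that a parabolic surface cannot approach such a domain without meeting it. It requires no bound on the curvature of the approaching surface.

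**Lemma 4.1.** *Let $\Omega$ be strongly unstable for $X$. Let $Y:S\to\mathbb R^3$ be a minimal immersion of a parabolic surface. Suppose that either*

*(i) $Y(S)\cap X(M)=\emptyset$, or*

*(ii) $S=M$, $Y=X$, and $X$ is injective.*

*Then there is an open set $V\subset\mathbb R^3$ containing $X(\Omega)$ such that $Y(S)\cap V\subset X(\Omega)$.*

*Proof.* Let $\phi\in C^\infty(\overline\Omega)$ be the first eigenfunction, normalized so that $0<\phi\le1$ in $\Omega$. Thus
$$\Delta_M\phi+\tfrac12|A|^2\phi=\mu\phi,\qquad\mu>0,\qquad\phi|_{\partial\Omega}=0.$$
Throughout this proof, $A$ is the second fundamental form of $X$.

**Step 1: lifting to the normal bundle.** On the normal bundle of $X$, put $\Phi(q,w)=X(q)+w$. Let
$$\mathcal N=\{(q,w):\ q\in\overline\Omega,\ w\perp T_q,\ |w|\le r\}.$$
In both cases, the compact sets $X(\overline\Omega)$ and $Y(\partial S)$ are disjoint. So we can fix $r>0$ small enough that $\Phi$ is a local diffeomorphism near $\mathcal N$, is at most $N$-to-one on $\mathcal N$ for some $N$, and satisfies $\Phi(\mathcal N)\cap Y(\partial S)=\emptyset$.

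Give $\mathcal N$ the flat metric pulled back by $\Phi$, and set
$$v(q,w)=|w|,\qquad\psi(q,w)=\phi(q).$$
Define
$$\widetilde S=\{(z,q,w):\ z\in S,\ q\in\Omega,\ w\perp T_q,\ 0<|w|<r,\ Y(z)=\Phi(q,w)\}.$$
This is a surface without boundary, possibly empty or disconnected. Its projection to $S$ is a local diffeomorphism and is at most $N$-to-one. With the metric pulled back from $S$, it is minimally immersed in $\mathcal N$. The cutoffs of $S$ lift to $\widetilde S$, and
$$\int_{\widetilde S}|\nabla\eta_k|^2\le N\int_S|\nabla\eta_k|^2\longrightarrow0. \tag{4.1}$$

We claim that $v$ has a positive lower bound on the part of $\widetilde S$ over any compact set $K\subset S$. Otherwise there are $(z_j,q_j,w_j)\in\widetilde S$ with $z_j\to z\in K$, $q_j\to q\in\overline\Omega$ and $w_j\to0$. Then $Y(z)=X(q)$, which is impossible in case (i). In case (ii), injectivity gives $z=q$. But then $\Phi(z_j,0)=\Phi(q_j,w_j)$ with $w_j\ne0$, contradicting the injectivity of $\Phi$ near $(q,0)$. This proves the claim.

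On $\widetilde S$, put
$$u=\sqrt v,\qquad\rho=u/\psi.$$
Let $0<\varepsilon<\sqrt r$. On $\{\rho\le\varepsilon\}$ we have $v\le\varepsilon^2\psi^2\le\varepsilon^2<r$. By the claim, both $v$ and $\psi$ are bounded away from zero on the part of this set over $K$. Consequently,
$$\{\rho\le\varepsilon,\ z\in K\}\ \text{ is compact in }\widetilde S\text{ for every compact }K\subset S. \tag{4.2}$$

**Step 2: a differential inequality.** In this step, $\nabla$ and $\Delta$ act on $\widetilde S$, and $|A|$ is evaluated at $q$. Constants $C$ depend only on $X|_{\overline\Omega}$, $\phi$ and $r$.

Let $t=|\nabla v|$. This is the sine of the angle between the tangent plane of $\widetilde S$ and the plane $P=(Dv)^\perp$, which is parallel to $T_q$.

Let $\pm\kappa$ be the principal curvatures of $X$ at $q$, so that $|A|^2=2\kappa^2$. The Hessian $D^2v$ annihilates $Dv$. Its eigenvalues on $P$ are $\kappa/(1+\kappa v)$ and $-\kappa/(1-\kappa v)$. If $\nu$ is a unit normal of $\widetilde S$, its component in $P$ has length $t$. Thus (2.1) gives
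$$\Delta v=\frac{-2\kappa^2v}{1-\kappa^2v^2}-D^2v(\nu,\nu)\le-|A|^2v+Ct^2.$$
For small $\varepsilon$, it follows that on $\{\rho\le\varepsilon\}$,
$$\frac{\Delta u}{u}=\frac{\Delta v}{2v}-\frac{t^2}{4v^2}\le-\frac12|A|^2-\frac{t^2}{8v^2}. \tag{4.3}$$

The function $\psi$ is smooth on all of $\mathcal N$. On the zero section, $\operatorname{tr}_{T_q}D^2\psi=\Delta_M\phi(q)$. Hence $|\Delta\psi-\Delta_M\phi(q)|\le C(v+t)$, and so
$$\frac{\Delta\psi}{\psi}\ge\mu-\frac12|A|^2-\frac{C(v+t)}{\psi}. \tag{4.4}$$

On $\{\rho\le\varepsilon\}$ we have $v/\psi\le\varepsilon^2$, and therefore
$$\frac{Ct}{\psi}\le\frac{t^2}{8v^2}+\frac{2C^2v^2}{\psi^2}\le\frac{t^2}{8v^2}+2C^2\varepsilon^4.$$
Subtract (4.3) from (4.4), and fix $\varepsilon$ small enough that $C\varepsilon^2+2C^2\varepsilon^4\le\mu/2$. We obtain
$$-\operatorname{div}(\psi^2\nabla\rho)=u\Delta\psi-\psi\Delta u\ge\frac\mu2\,u\psi\qquad\text{on }\{\rho\le\varepsilon\}. \tag{4.5}$$

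**Step 3: using parabolicity.** Let $b=(\varepsilon-\rho)_+$. By (4.2), $\eta_k^2b$ is a compactly supported Lipschitz function on $\widetilde S$. Testing (4.5) against it gives
$$
\begin{aligned}
\frac\mu2\int_{\widetilde S}\eta_k^2\,b\,u\psi
&\le-\int_{\widetilde S}\psi^2\eta_k^2|\nabla b|^2-2\int_{\widetilde S}\psi^2\eta_kb\,\langle\nabla\eta_k,\nabla b\rangle\\
&\le\int_{\widetilde S}\psi^2b^2|\nabla\eta_k|^2\le\varepsilon^2\int_{\widetilde S}|\nabla\eta_k|^2.
\end{aligned}
$$
By (4.1), $b\equiv0$. Thus $Y(S)$ contains no point $\Phi(q,w)$ with $q\in\Omega$ and $0<|w|<\varepsilon^2\phi(q)^2$. The open set
$$V=\Phi\big(\{(q,w):\ q\in\Omega,\ |w|<\varepsilon^2\phi(q)^2\}\big)$$
has the required property. ∎

**Lemma 4.2.** *Let $X:M\to\mathbb R^3$ be a minimal immersion of a parabolic surface. Suppose that either $\partial M=\emptyset$ and $A\not\equiv0$, or $\int_M|A|^2=\infty$. Then every interior point lies in a strongly unstable domain.*

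*Proof.* It suffices to find a Lipschitz function $\xi$, compactly supported in $\operatorname{int}M$, with
$$\int|\nabla\xi|^2<\frac12\int|A|^2\xi^2.$$
We can then take any connected smooth domain $\Omega\Subset\operatorname{int}M$ containing its support and the given point.

In the first case, $\xi=\eta_k$ works for large $k$. In the second, fix $j$ such that $\eta_j=1$ near $\partial M$, and take $\xi=\eta_k-\eta_j$. As $k\to\infty$, the left side stays bounded and the right side tends to infinity. ∎

A nonflat parabolic surface with boundary may have no strongly unstable domain. By Lemma 4.2 it then has finite total curvature, which allows us to localize in the tangent plane.

**Lemma 4.3.** *Let $X:M\to\mathbb R^3$ be an injective minimal immersion of a parabolic surface, with $0<\int_M|A|^2<\infty$. Then $X(\operatorname{int}M)\cap Z_\infty=\emptyset$.*

*Proof.* Let $p=X(z_0)$ with $z_0\in\operatorname{int}M$. Choose a small open ball $B$ about $p$, disjoint from $X(\partial M)$, and an open disc $W\Subset\operatorname{int}M$ about $z_0$, such that $X(W)$ is a graph dividing $B$ into two open sets $B^+$ and $B^-$. By injectivity, $X^{-1}(B)$ is the disjoint union of the three *open* sets
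$$W,\qquad S^+=X^{-1}(B^+),\qquad S^-=X^{-1}(B^-).$$

The disc $W$ has finite area. By symmetry and compactness of the Grassmannian, it suffices to prove the following. For each two-plane $P$, there are neighbourhoods $O$ of $P$ and $V$ of $p$ such that
$$\operatorname{Area}\{z\in S^+:\ X(z)\in V,\ T_z\in O\}<\infty. \tag{4.6}$$

The affine plane $p+P$ contains points of $B^-$ arbitrarily close to $p$. If $P\ne T_{z_0}$, this follows from transversality. If $P=T_{z_0}$, the height of $X$ above $p+P$ is a nonconstant harmonic function, so it takes both signs arbitrarily near $z_0$.

Choose $a\in(p+P)\cap B^-$ so close to $p$ that $\overline B_{2\ell}(a)\subset B$, where $\ell=|p-a|$. Choose $s>0$ with $B_s(a)\subset B^-$. Use coordinates in which $a=0$ and $P=\{x_3=0\}$, and put
$$f(x)=\frac1{|x|}-\frac1{2\ell}-\frac{4x_3^2}{s^3},\qquad K=\{x:\ |x|\ge s,\ f(x)\ge0\}.$$
Then $f(p)>0$, and $K$ is a compact subset of $B$. On $K$ we have $x_3^2\le s^2/4$, so
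$$\operatorname{tr}_PD^2f=\frac{|x|^2-3x_3^2}{|x|^5}>0.$$
By compactness, there is $c>0$ such that $\operatorname{tr}_{P'}D^2f\ge c$ on $K$ for all $P'$ in a neighbourhood $O'$ of $P$. Choose a smooth function $\chi$ on the Grassmannian, with values in $[0,1]$, supported in $O'$ and equal to $1$ on a neighbourhood $O$ of $P$.

Define $h=f_+^3\circ X$ on $S^+$, and $h=0$ elsewhere. The open sets $S^+$, $W\cup S^-$ and $M\setminus X^{-1}(K)$ cover $M$, and $h$ vanishes on the last two. Hence $h$ is a bounded $C^2$ function that vanishes near $\partial M$.

Apply (2.2) with $\xi=\eta_k\chi(T)$. Since $|\nabla\xi|\le|\nabla\eta_k|+C|A|$, letting $k\to\infty$ gives
$$3c\int_{S^+}\chi(T)^2f_+^5\le C\int_M|A|^2<\infty.$$
As $f(p)>0$, this proves (4.6). ∎

## 5. Proof of Theorem B

**Finite area.** If $A\equiv0$, then $X$ maps injectively into a plane, and the claim is clear. Assume $A\not\equiv0$. We first show that
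$$X(\operatorname{int}M)\cap Z_\infty=\emptyset. \tag{5.1}$$
If the total curvature is finite, this is Lemma 4.3. Otherwise, each interior point lies in a strongly unstable domain $\Omega$, by Lemma 4.2. Lemma 4.1 and injectivity give an open set $V\supset X(\Omega)$ with $X^{-1}(V)=\Omega$. Since $\Omega$ has finite area, (5.1) follows.

Suppose that $Z_\infty\ne\emptyset$. By (5.1) and Lemmas 3.1 and 3.2, the function
$$u=\operatorname{dist}(X,Z_\infty)^{1/2}$$
is positive, locally Lipschitz and superharmonic on $\operatorname{int}M$.

Remove from $M$ a small open collar of $\partial M$, or a small open disc if $\partial M=\emptyset$. What remains is a connected surface $M'\subset\operatorname{int}M$ with nonempty compact boundary. Choose $m$ with $0<m<\min_{\partial M'}u$.

On $M'$, the function $w=(m-u)_+$ is bounded and subharmonic, and it vanishes near $\partial M'$. Testing $\Delta w\ge0$ against $\eta_k^2w$ gives
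$$\int_{M'}\eta_k^2|\nabla w|^2\le4\int_{M'}w^2|\nabla\eta_k|^2\longrightarrow0.$$
Thus $w\equiv0$, so $X(M')$ has distance at least $m^2$ from $Z_\infty$. Since $M\setminus M'$ has finite area, this contradicts the definition of $Z_\infty$.

Therefore $Z_\infty=\emptyset$, and the preimage of every ball has finite area.

**Properness.** Suppose that $M$ is complete and $X$ is not proper. Closed bounded subsets of $M$ are compact. So there are infinitely many points $z_j$, at intrinsic distance more than $2$ from each other and from $\partial M$, such that the sequence $X(z_j)$ is bounded.

The intrinsic unit balls about these points are disjoint, and each has area at least $\pi$ by Lemma 2.1. They all map into one Euclidean ball. This contradicts the first part. ∎

## 6. Removable singularities and the conjecture

### Proof of Theorem C

**Step 1: at each $z_0\in E$, either $X$ is bounded nearby or $|X|\to\infty$.**

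Take a conformal coordinate $z$ centred at $z_0$. Since $E$ has zero length, almost every small circle $C_r=\{|z|=r\}$ misses $E$. We use only such radii. The surface
$$M_r=\{|z|\le r\}\setminus E$$
is connected and parabolic, with boundary $C_r$. Fix one such radius $r_0$.

Suppose that $|X|$ does not tend to infinity at $z_0$. Then there are $R>0$ and points $z_j\to z_0$ with $|X(z_j)|<R$. Put
$$a(r)=\operatorname{Area}\{z\in M_r:\ |X(z)|<R+4\},\qquad\beta=\min(|X|,R+4).$$
Theorem B gives $a(r_0)<\infty$. Hence $a(r)\to0$ as $r\to0$. By the Cauchy–Schwarz inequality and conformal invariance of the Dirichlet integral,
$$\int_0^{r_0}\big(\operatorname{osc}_{C_r}\beta\big)^2\,\frac{dr}{2\pi r}\le\int_{M_{r_0}}|\nabla\beta|^2\le a(r_0)<\infty.$$
We can therefore choose $r$ with $a(r)<\pi$ and $\operatorname{osc}_{C_r}\beta<1$.

Since $a(r)<\pi$, Lemma 2.1 applied to $M_r$ shows that
$$z\in M_r,\quad|X(z)|\le R+3\quad\Longrightarrow\quad\operatorname{dist}\big(X(z),X(C_r)\big)<1. \tag{6.1}$$
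Applying (6.1) to some $z_j\in M_r$ gives $\min_{C_r}|X|<R+1$. The oscillation bound then gives $\max_{C_r}|X|<R+2$. By (6.1) again, $|X|$ never equals $R+3$ on $M_r$. Since $M_r$ is connected, $|X|<R+3$ there. This proves Step 1.

Let $U_0$ be the open set of points near which $X$ is bounded. Then $X$ extends harmonically to $U_0$, and the extension is weakly conformal by continuity. Set $\widehat X=\infty$ on $U\setminus U_0$. By Step 1 and the density of $U\setminus E$, the map $\widehat X$ is continuous.

**Step 2: the extension has no branch points.**

Let $\Gamma\subset\mathbb R^3$ be the set of values that $\widehat X$ takes more than once. Since $X$ is injective, $\Gamma\subset\widehat X(E\cap U_0)$. As $\widehat X$ is locally Lipschitz on $U_0$,
$$\mathcal H^1(\Gamma)=0. \tag{6.2}$$

Suppose that $z=0$ is a branch point in a local coordinate. After a similarity of $\mathbb R^3=\mathbb C\times\mathbb R$, the Taylor expansion has the form
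$$\widehat X=(F,x_3)=(z^m,0)+O(|z|^{m+1}),\qquad m\ge2.$$
The function $\zeta=z(F/z^m)^{1/m}$ satisfies $\zeta=z+O(|z|^2)$ and $d\zeta=dz+O(|z|)$. It is therefore a $C^1$ local coordinate, and $F=\zeta^m$.

On each small circle $|\zeta|=s$, the continuous function
$$x_3(\zeta)-x_3(e^{2\pi i/m}\zeta)$$
has mean zero, so it vanishes somewhere. Thus, for every small $s>0$, the set $\Gamma$ contains a point at distance $s^m$ from the vertical axis. Distance to an axis is a Lipschitz function, so this contradicts (6.2).

**Step 3: the extension is injective on $U_0$.**

Suppose that two distinct points have the same image, and consider the images of small disjoint discs about them. If the two tangent planes differ, these images meet along an arc, contradicting (6.2).

If the tangent planes agree, the images are locally minimal graphs over that plane. The difference of the graphing functions solves a linear elliptic equation with no zeroth order term, and it vanishes at the centre. By the maximum principle, it vanishes somewhere on every small circle about the centre. As in Step 2, this contradicts (6.2). ∎

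### Proof of Theorem A

If $U$ is compact in Theorem C, then the preimage under $\widehat X$ of a compact subset of $\mathbb R^3$ is closed in $U$, hence compact. So $\widehat X:U_0\to\mathbb R^3$ is a proper embedding.

Apply this with $U=\mathbb C\cup\{\infty\}$ and $E=\{\infty\}$. A harmonic map from a closed surface to $\mathbb R^3$ is constant, so $U_0=\mathbb C$. Thus $X$ itself is a proper embedding.

Meeks and Rosenberg [MR1] proved that a properly embedded, simply connected minimal surface in $\mathbb R^3$ is a plane or a helicoid. This completes the proof. ∎

### Proof of Corollary D

It is classical that a Riemann surface $M$ of finite genus is conformally a domain in a closed Riemann surface $U$ of the same genus. If $M$ is parabolic, then $E=U\setminus M$ is polar. As above, $X$ extends to a proper minimal embedding of a domain $U_0$ with $M\subset U_0\subset U$. The set $U_0\setminus M$ is polar and closed in $U_0$.

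The last assertion follows from the classification completed by Meeks, Pérez and Ros [MPR2]: every properly embedded minimal planar domain in $\mathbb R^3$ is a plane, a helicoid, a catenoid or a Riemann minimal example. ∎

## 7. Proof of Theorem E

Delete the branch points. Both surfaces remain parabolic, since we can multiply $\eta_k$ by logarithmic cutoffs around the finitely many branch points in its support. We may therefore assume that $X$ and $Y$ are immersions.

Suppose that $X$ is not flat. By Lemmas 4.2 and 4.1(i), $X(M)$ is disjoint from $Z=\overline{Y(S)}$. By Lemma 3.1(b), $Z$ is a minimal set. Let $\delta=\operatorname{dist}(\cdot,Z)$. Lemma 3.2 and the parabolicity of $M$ show that $\delta\circ X$ is a constant $d>0$.

Fix $z_0\in M$, and choose a vector $b$ with $|b|=d$ and $X(z_0)+b\in Z$. The translated immersion $X+b/2$ also misses $Z$, so its distance to $Z$ is also constant. Evaluating at $z_0$ shows that this constant is $d/2$.

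For any $z\in M$, let $p\in Z$ be a nearest point to $X(z)+b/2$. Then
$$d\le|p-X(z)|\le|p-X(z)-b/2|+|b/2|=d.$$
Equality in the triangle inequality forces $p=X(z)+b$. The function $|X-p|$ attains its minimum $d$ at $z$, so $b\perp T_z$. Since $z$ was arbitrary, $X$ is flat, which is a contradiction.

By symmetry, both images lie in planes, say $P_X$ and $P_Y$. The set $X(M)$ is a domain in $P_X$. Its complement in $P_X$ is polar, since otherwise its Green function would pull back to a nonconstant positive superharmonic function on $M$. Likewise, $P_Y\setminus Y(S)$ is polar.

If $P_X$ and $P_Y$ met, they would share a line. Since the images are disjoint, this line would be covered by two sets of zero length, which is impossible. Hence the planes are distinct and parallel. ∎
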